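\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\thesection.\alph{subsection}}
\newtheorem*{main}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remarks}[equation]{Remarks}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\lcr}{[\![}
\newcommand{\rcr}{]\!]}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Sp}{Sp}

\title[A converse to K.~Saito's construction]
{Gauss-Manin systems, Stokes data\\ and a converse to K.~Saito's construction}
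\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the germs of Frobenius manifolds which the method of primitive forms produces from a tame function, considered above a simply connected domain of the complex line: they are those with smooth spectral cover and integral Stokes matrix. The function can always be taken to be a convenient nondegenerate Laurent polynomial, in four variables if the germ is semisimple. We also show that every Frobenius structure on the base of the universal unfolding of a hypersurface singularity comes from a primitive form.
\end{abstract}

\maketitle

\section*{Introduction}
The theory of primitive forms \cite{KSaito,MSaito} makes the base of the universal unfolding of an isolated hypersurface singularity into a Frobenius manifold.\footnote{All Frobenius manifolds below have a flat unit and an Euler vector field.} A.~Douai and C.~Sabbah \cite{DS} have carried this construction over to tame functions on affine manifolds, notably to convenient nondegenerate Laurent polynomials. The resulting Frobenius manifolds share two properties. Their \emph{spectral cover}, that is, the analytic spectrum of their sheaf of algebras of vector fields, is smooth, since it is the critical set of a versal family. Their Stokes matrices are integral, since they consist of intersection numbers of vanishing cycles.

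The inverse problem is to recognize the Frobenius manifolds which arise in this way. One meets it in mirror symmetry, when starting from quantum cohomology and looking for a Landau-Ginzburg potential. In this article we show that the two properties above are sufficient, provided that the function is considered above a simply connected domain $D\subset\CC$, so that only the critical points with value in $D$ are unfolded.

\begin{main}
A germ of Frobenius manifold is defined by a primitive form of a tame function above a simply connected domain if and only if its spectral cover is smooth and its Stokes matrices are integral. The function can then be chosen to be a convenient nondegenerate Laurent polynomial.
\end{main}

The precise statement is Theorem~\ref{th:main}. The germ is not assumed to be semisimple. If its algebra is local, integrality turns out to be automatic (Corollary~\ref{cor:local}). We also obtain, for any M-tame function, the description of the Brieskorn lattice of an unfolding by local and Stokes data which was expected in \cite[\S3.c]{DS} (Corollary~\ref{cor:unfolding}).

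The closest earlier results are the following. C.~Hertling \cite[Th.~5.6]{Hertling} proved that an irreducible germ of F-manifold with smooth spectral cover is the base of the universal unfolding of a singularity. This concerns the multiplication, and leaves the metric aside; the connections which an F-manifold may carry are studied in \cite{DH}. At a semisimple point, B.~Dubrovin \cite{Dubrovin96} classified Frobenius manifolds by monodromy data and represented them by a superpotential on a Riemann surface (see also \cite{DNOPS}); this superpotential has in general infinitely many critical points. Independence of the choice of the unfolding has been obtained under a generation assumption in \cite{Douai}, by means of \cite{HM}.

Our proof has two parts:
\begin{itemize}
\item a classification by Stokes data of the connections with smooth spectral cover (\S\ref{sec:connections}), which is applied in \S\S\ref{sec:domain} and \ref{sec:frobenius};
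\item the realization of arbitrary critical points, critical values and integral Stokes data by a Laurent polynomial (\S\ref{sec:laurent}).
\end{itemize}
The formal step of the first part is an elementary form, with a pairing, of the local uniqueness of simple holonomic systems \cite{SKK,Pham79}, and the gluing step is the usual one (cf.\ \cite{HS}). The second part relies on A.~Beauville's computation of the monodromy of hypersurfaces \cite{Beauville}.

Let us also say what is not proved. The domain $D$ cannot be dispensed with (Remark~\ref{rem:final}(1)), and we do not characterize the Frobenius manifolds for which it can be chosen to contain all the critical values. Nor do we prove that Stokes matrices of quantum cohomology are integral, as predicted in \cite{Dubrovin98}. The theorem shows that, in the semisimple case, this prediction is equivalent to the existence of a mirror in the above sense.

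\section{Connections with smooth spectral cover}\label{sec:connections}

\subsection{Notation}
Let $X=(X,x^o)$ be a germ of complex manifold, with coordinates $x_1,\dots,x_\mu$ centered at $x^o$, and put $\cO=\CC\{x,\theta\}$, $\wh\cO=\CC\lcr x,\theta\rcr$. A bar denotes the pull-back by $\theta\mapsto-\theta$. Following Hertling, a \emph{TEP structure of weight $n$} on $X$ consists of
\begin{itemize}
\item a free $\cO$-module $G_0$ of finite rank;
\item an integrable connection $\nabla$ on $G=G_0[\theta^{-1}]$ such that $G_0$ is stable by $\theta^2\nabla_{\partial_\theta}$ and by the operators $y_j=-\theta\nabla_{\partial_{x_j}}$;
\item a flat perfect pairing $S:G_0\otimes\ov G_0\to\theta^n\cO$ with $S(h,\ov g)=(-1)^n\ov{S(g,\ov h)}$.
\end{itemize}
We put $\wh G_0=\wh\cO\otimes G_0$. Isomorphisms, formal or not, preserve $\nabla$ and $S$.

Denote also by $y_j$ the fibre coordinates on $T^*X$. Let $C\subset T^*X$ be a smooth Lagrangian multigerm, finite over $X$, let $C^o$ be the finite set of its points above $x^o$, and let $u\in\cO_C$. We say that $G_0$ has \emph{type $(C,u)$} if the action of $x$ and $y$ makes $G_0/\theta G_0$ a free $\cO_C$-module of rank one, on which $\theta^2\nabla_{\partial_\theta}$ acts as $u$. As $C$ is Lagrangian, there is for each $p\in C^o$ a partition $\{1,\dots,\mu\}=I\sqcup J$ such that
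\begin{equation}\label{eq:coord}
(y_I,x_J)\text{ is a coordinate system on }(C,p).
\end{equation}

\subsection{Formal uniqueness and convergence}

\begin{proposition}\label{prop:formal}
Two TEP structures with the same weight and the same type $(C,u)$ are isomorphic over $\wh\cO$.
\end{proposition}

\begin{proof}
Let $\cW=\wh\cO\langle y_1,\dots,y_\mu\rangle$, with $[x_j,y_k]=\theta\delta_{jk}$. We compare successively the $\cW$-modules, the pairings and the actions of $\partial_\theta$.

(1) The finite dimensional space $\wh G_0/(x,\theta)^k\wh G_0$ is a $\cW$-module. Decompose it into joint generalized eigenspaces of the commuting operators $y_j$. These are indexed by $C^o$, and they are stable by $\cW$ because $(\operatorname{ad}y_j)^2x_l=0$. In the limit we get $\wh G_0=\bigoplus_p\wh G_{0,p}$.

Fix $p$ and a partition as in \eqref{eq:coord}. The operators $q=(y_I-y_I(p),x_J)$ commute and are topologically nilpotent on $\wh G_{0,p}$, which is thus a $\CC\lcr q,\theta\rcr$-module. It is free of rank one, being $\theta$-adically complete, without $\theta$-torsion, and equal to $\wh\cO_{C,p}=\CC\lcr q\rcr$ modulo $\theta$. The remaining operators $r=(x_I,-y_J)$ commute with each other and satisfy $[r_k,q_l]=\theta\delta_{kl}$. In a basis, they therefore take the form
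\[
r_k=\theta\partial_{q_k}+a_k(q,\theta),
\]
where the form $a=\sum a_kdq_k$ is closed. Modulo $\theta$, $a_k$ is the function $r_k$ on $C$. Hence the forms $a$ attached to our two structures differ by $\theta\,d_q\phi$ for some $\phi\in\CC\lcr q,\theta\rcr$, and a change of basis by $e^{\phi}$ makes them equal. The two $\cW$-modules are thus isomorphic, and we identify them. The same formulas show that a $\cW$-linear endomorphism acts on each $\wh G_{0,p}$ by an element of $\CC\lcr\theta\rcr$.

(2) Let $S,S'$ be the two pairings. The adjoint of the projector onto $\wh G_{0,p}$, for either of them, is a $\cW$-linear idempotent. It agrees with this projector modulo~$\theta$, since the $y_j$ are self-adjoint modulo $\theta$, so it is equal to it. The adjoint of an endomorphism $(s_p(\theta))_p$ is therefore $(s_p(-\theta))_p$. Write $S'=S(s\,\cdot,\cdot)$. By flatness, $s$ is a $\cW$-linear automorphism, and by the symmetry of $S$ and $S'$ each $s_p$ is even. Changing our identification by an even square root of $s$, we get $S=S'$.

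(3) The two operators $\theta^2\nabla_{\partial_\theta}$ differ by a $\cW$-linear endomorphism which vanishes modulo $\theta$, say $(\theta b_p(\theta))_p$. As $S$ is flat for both connections, each $b_p$ is odd. The gauge transformation $\exp\int_0^\theta b_p\,d\theta/\theta$ is then the exponential of an odd series. It preserves $S$, and it exchanges the two connections.
\end{proof}

\begin{lemma}\label{lem:conv}
A formal isomorphism between two TEP structures converges as soon as its restriction to $x^o$ does.
\end{lemma}

\begin{proof}
In holomorphic bases, the isomorphism $\wh\Phi$ solves an integrable linear system $\theta\partial_{x_j}\wh\Phi=A_j\wh\Phi$, with $A_j$ holomorphic on a polydisc. For $\theta\neq0$ small, let $\Phi(x,\theta)$ be the solution with initial value $\wh\Phi(x^o,\theta)$. It is holomorphic in $(x,\theta)$. The system expresses the derivatives $\partial_x^\alpha\Phi(x^o,\theta)$ and $\partial_x^\alpha\wh\Phi(x^o,\theta)$ by the same formula in terms of the initial value, with coefficients meromorphic in $\theta$. These derivatives are thus equal, and have no pole at $\theta=0$. The coefficients of the negative powers of $\theta$ in the Laurent expansion of $\Phi$ consequently vanish to infinite order at $x^o$. So $\Phi$ is holomorphic, and its Taylor series is $\wh\Phi$.
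\end{proof}

\subsection{The Stokes form}\label{subsec:stokes}
By a \emph{solution} of $G$ we mean a flat section of the dual bundle, over $\theta>0$ unless otherwise stated. The space of solutions carries the nondegenerate bilinear form
\begin{equation}\label{eq:L}
L(a,b)=\kappa\,S^*(a,b^-),
\end{equation}
where $S^*$ is dual to $S$, $b^-$ is the continuation of $b$ to $\theta<0$ through the upper half-plane, and $\kappa\neq0$ is a constant which will be fixed in \S\ref{sec:domain}. This form does not depend on $x$ or $\theta$.

Let $G_0'=\bigoplus_{i=1}^rG_0^{(i)}$ be an orthogonal sum of TEP structures. Assume that, on the restriction of $G^{(i)}$ to $x^o$, the connection $\nabla-c_i\,d\theta/\theta^2$ has a regular singularity, the numbers $c_i$ being distinct. To simplify the notation we assume throughout that
\[
\im c_1>\dots>\im c_r;
\]
in general, one replaces the real axis by a generic line. Let $H=\bigoplus H_i$ be the space of solutions of $G'$ and let $L'$ be its form. A bilinear form $L$ on $H$ is called \emph{admissible} if it agrees with $L'$ on each $H_i$ and if $L(H_i,H_j)=0$ for $i>j$.

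A \emph{marked} structure is a TEP structure $G_0$ with an isomorphism $\wh\Phi:\wh G'_0\to\wh G_0$. Let $V_\pm$ be opposite open sectors, slightly larger than $\{\pm\re\theta\geq0\}$. At $x^o$, there is a unique flat isomorphism $\Phi_\pm$ on $V_\pm$ asymptotic to $\wh\Phi$ (see \cite{Malgrange} or \cite[Chap.~II]{Sabbah}). We use the same letters for the induced maps on solutions. The \emph{Stokes form} of the marked structure is the form $L$ on $H$ obtained from \eqref{eq:L} through $\Phi_+$.

\begin{theorem}\label{th:stokes}
The Stokes form induces a bijection from the set of isomorphism classes of marked structures to the set of admissible forms. Moreover, $\Phi_+$ extends to a flat isomorphism on $V_+\times X$ which is bounded, as well as its inverse.
\end{theorem}

\begin{proof}
On the upper component of $V_+\cap V_-$, the flat automorphism $\sigma=\Phi_-^{-1}\Phi_+$ is asymptotic to the identity. As the elements of $H_j$ behave like $e^{-c_j/\theta}$ up to moderate factors, this means exactly that
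\begin{equation}\label{eq:sigma}
(\sigma-1)H_j\subset\textstyle\bigoplus_{i<j}H_i\quad\text{for all }j.
\end{equation}
By uniqueness, $\Phi_-$ is the inverse adjoint of $\Phi_+$. It follows that $L(a,b)=L'(a,\sigma b)$, and that the transition map on the lower component is the adjoint of $\sigma$. The first relation is a bijection between the automorphisms satisfying \eqref{eq:sigma} and the admissible forms.

If two marked structures have the same Stokes form, they thus have the same transition maps. The formal isomorphism between them then converges at $x^o$, hence everywhere by Lemma~\ref{lem:conv}.

Conversely, let $\sigma$ satisfy \eqref{eq:sigma}. Extend $\sigma$ and its adjoint along $X$ by parallel transport. In a holomorphic basis, $\sigma-1$ is $O(e^{-\epsilon/|\theta|})$ at $x^o$ for some $\epsilon>0$, and it solves a linear system in $x$ with coefficients $O(1/|\theta|)$. By Gronwall's lemma, it is $O(e^{-\epsilon/2|\theta|})$ uniformly near $x^o$. The same holds for the adjoint. According to the Malgrange-Sibuya theorem with parameters \cite[\S II.6]{Sabbah}, such a cocycle can be written as $\Phi_-^{-1}\Phi_+$, where $\Phi_\pm$ are matrices on $V_\pm\times X$ with a common invertible asymptotic expansion. The transforms of $\nabla$ and $S$ by $\Phi_\pm$ are single-valued and have asymptotic expansions, so they define a TEP structure. It is marked by the expansion of $\Phi_\pm$, and its transition map is $\sigma$. This proves surjectivity, and also the last assertion, in view of injectivity.
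\end{proof}

\section{The Brieskorn lattice above a domain}\label{sec:domain}

\subsection{Construction}
Let $f$ be an M-tame function on an affine manifold of dimension $n\geq2$, for instance a convenient nondegenerate Laurent polynomial, and let $F$ be a deformation of $f$ parametrized by $X$. In \cite[\S2]{DS}, a Gauss-Manin system with a lattice and a duality morphism is attached to $F$ on the product of a large disc with $X$. It is then extended to $\CC\times X$, with a regular singularity at infinity, and its partial Fourier transform is a TEP structure of weight $n$.

By a \emph{domain} we will mean a Jordan domain $D\subset\CC$ whose boundary contains no critical value of $f$. We may restrict the Gauss-Manin system to $D\times X$ before extending it. Indeed, the extension \cite[\S1.a]{DS} only requires that the complements of the singular locus in $D\times X$ and in $\CC\times X$ have the same fundamental group. We denote by $G_0(F,D)$ the resulting TEP structure. If $D$ contains all the critical values, it is the Brieskorn lattice of \cite{DS}.

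The construction also applies to a deformation $F_p$ of a germ $f_p$ with an isolated critical point. Given a finite family $(F_p)$ of these, we put $G'_0=\bigoplus_pG_0(F_p)$. Let $C$ be the relative critical set of the family. We say that the family is \emph{universal} if the Kodaira-Spencer map $\xi\mapsto\xi(F)_{|C}$ is an isomorphism $\Theta_X\to\cO_C$. Then $C$ is smooth, $d_xF$ embeds it in $T^*X$ as a Lagrangian multigerm, and $G'_0$ has type $(C,F_{|C})$. Any two universal families deforming $(f_p)$ are isomorphic by a map which is the identity on the special fibre (see \cite{AGV}, \cite[Chap.~5]{Hertling}). We say that $F$ is \emph{universal above $D$} if its germs at the critical points with value in $D$ form a universal family.

\subsection{Vanishing cycles}\label{subsec:vanishing}
Let $c_1,\dots,c_r$ be the distinct critical values of the $f_p$, and let $H_{i,\ZZ}$ be the sum of the Milnor lattices of those $f_p$ which have the value $c_i$. Put $H_\ZZ=\bigoplus H_{i,\ZZ}$. Fix $t_0\gg0$ and smooth simple paths $\ell_i$ from $c_i$ to $t_0$, which first run horizontally far to the right, and which meet only at $t_0$, with distinct tangents.

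We use the following classical facts (see \cite{Pham85}, \cite[Chap.~XII]{Malgrange}, \cite{DHMS}, and \cite[\S\S1.d--1.f, 2.d]{DS} for the marking).
\begin{enumerate}
\item[(V1)] $G'_0$ satisfies the assumptions of \S\ref{subsec:stokes}, and Laplace integrals identify $H_i$ with $\CC\otimes H_{i,\ZZ}$. One can choose $\kappa$, depending only on $n$, so that $L'$ is the Seifert form, normalized to take the value $1$ on vanishing cycles.
\item[(V2)] Let $x\in X$ be such that the $F_p(\cdot,x)$ have nondegenerate critical points, whose values $u_a$ have distinct imaginary parts. The cycles $e_a$ which vanish along the horizontal half-lines form a basis of $H_\ZZ$, and $e^{u_a/\theta}e_a$ has moderate growth on $\re\theta\geq0$.
\item[(V3)] If the $F_p$ are the germs of $F$ at the critical points above $D$, microlocalization defines a marking of $G_0(F,D)$. Its Stokes form satisfies
\[
L(a,b)=\pm\langle a,b\rangle\qquad(a\in H_{i,\ZZ},\ b\in H_{j,\ZZ},\ i<j).
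\]
Here $\langle a,b\rangle$ is the intersection number of the cycles transported along a system of paths in $D$ isotopic to $(\ell_i)$ in $\CC$ relative to the $c_i$. The sign depends only on $n$.
\end{enumerate}

For a TEP structure marked by $G_0'$ and a point $x$ as in (V2), there is a basis of solutions $e_a$, unique up to signs, such that $e^{u_a/\theta}e_a$ has moderate growth on $\re\theta\geq0$ and $L(e_a,e_a)=1$. The matrix $(L(e_a,e_b))$ is the \emph{Stokes matrix} at $x$. Other choices of $x$ and of the direction change it by the action of the braid group and by signs \cite{Dubrovin96}, which do not affect its integrality.

\begin{proposition}\label{prop:integral}
Let $(F_p)$ be universal and let $G_0$ be marked by $G'_0$. The Stokes matrices of $G_0$ are integral if and only if its Stokes form is integral on $H_\ZZ$.
\end{proposition}

\begin{proof}
Take $x$ near $x^o$ and $e_a$ as in (V2). By the last assertion of Theorem~\ref{th:stokes}, the solutions $\Phi_+e_a$ satisfy the required growth condition. Each $e_a$ belongs to some $H_i$, so $L(e_a,e_a)=L'(e_a,e_a)=1$. The Stokes matrix at $x$ is thus the matrix of the Stokes form in a basis of $H_\ZZ$.
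\end{proof}

\section{Recognition of Saito structures}\label{sec:frobenius}

\subsection{Primitive forms}\label{subsec:primitive}

\begin{definition}
A \emph{primitive form} for a TEP structure $G_0$ of weight $n$ on $X$ is a pair $(B,\omega)$ where
\begin{enumerate}
\item $B\subset G_0$ is a $\CC$-vector space with $\cO\otimes B=G_0$ and $S(B,\ov B)\subset\CC\theta^n$, in a basis of which the matrix of $\nabla$ takes Birkhoff's form
\[
-\frac1\theta\sum_jC_j(x)\,dx_j+\Big(\frac{A_0(x)}\theta+A_\infty\Big)\frac{d\theta}\theta;
\]
\item $\omega\in B$ is an eigenvector of $A_\infty$ such that $\xi\mapsto-\theta\nabla_\xi\omega$ is an isomorphism $\Theta_X\to\cO_X\otimes B$.
\end{enumerate}
\end{definition}

As in \cite{KSaito}, no compatibility with the Malgrange-Kashiwara filtration is imposed. Through the isomorphism in (2), a primitive form defines a Frobenius structure on $X$ (see \cite[\S3.b]{DS}, \cite[Chap.~VII]{Sabbah}).

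Conversely, let $(X,\star,e,g,E)$ be a germ of Frobenius manifold, with $\mathcal{L}_Eg=(2-d)g$ and Levi-Civita connection $\nabla^g$. For any $n$, the module $G_0(X)=\cO\otimes\Theta_X$ is a TEP structure of weight $n$ if we put $S=\theta^ng$ and, for vector fields $\xi,\eta$,
\[
\nabla_\xi\eta=\nabla^g_\xi\eta-\frac1\theta\,\xi\star\eta,\qquad
\theta^2\nabla_{\partial_\theta}\eta=E\star\eta+\theta\Big(\frac{2-d+n}2\,\eta-\nabla^g_\eta E\Big).
\]
The space of flat vector fields and the unit $e$ form a primitive form, which gives back the Frobenius structure. Therefore, \emph{any TEP structure isomorphic to $G_0(X)$ has a primitive form defining $X$}.

\subsection{Frobenius manifolds with smooth spectral cover}
The spectral cover of $X$ is the analytic spectrum $C\subset T^*X$ of $(\Theta_X,\star)$. It is finite and flat over $X$. Let $u\in\cO_C$ correspond to $E$. We call \emph{corank} of $X$ the largest embedding dimension of a local factor of the algebra $T_{x^o}X$.

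\begin{theorem}\label{th:smooth}
Assume that $C$ is smooth, and let $n\geq2$ be at least equal to the corank of $X$. There exists a universal family $(F_p)_{p\in C^o}$ of germs in $n$ variables, parametrized by $X$, which induces $\star$ and $E$. For any such family, $G_0(X)$ admits a marking by $G'_0=\bigoplus G_0(F_p)$, and it is determined by the corresponding Stokes form.
\end{theorem}

\begin{proof}
The first assertion is due to Hertling; we recall the argument. Being reduced, $C$ is \'etale over a dense open set of $X$. There, the eigenvalues $u_a$ of $E\star$ are canonical coordinates, and $C$ is the union of the graphs of the $du_a$. Hence $\sum y_jdx_j=du$ on $C$, and $C$ is Lagrangian. Near $p\in C^o$, express $\psi=u-y_I\cdot x_I$ in the coordinates \eqref{eq:coord}, and put
\[
F_p(z,x)=z\cdot x_I+\psi(z,x_J),\qquad z\text{ near }y_I(p).
\]
As $d\psi=-x_I\cdot dy_I+y_J\cdot dx_J$, the map $d_xF_p$ identifies the relative critical set of $F_p$ with $(C,p)$, and $F_p$ restricts to $u$ on it. The Kodaira-Spencer map is then the tautological isomorphism $\Theta_X=\cO_C$. We reach $n$ variables by adding or splitting off squares.

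Now $G_0(X)$ and $G'_0$ both have weight $n$ and type $(C,u)$. Apply Proposition~\ref{prop:formal} and Theorem~\ref{th:stokes}.
\end{proof}

\begin{corollary}\label{cor:local}
Let $X$ be the base of the universal unfolding $F$ of an isolated hypersurface singularity, with its multiplication and its Euler vector field. Every Frobenius structure inducing them comes from a primitive form of $G_0(F)$. In particular, its Stokes matrices are integral, and $d$ and the eigenvalues of $\nabla^gE$ are rational.
\end{corollary}

\begin{proof}
Here $r=1$, so $L'$ is the only admissible form and $G_0(X)\simeq G_0(F)$. By the monodromy theorem, the residue $(2-d+n)/2-\nabla^gE$ has rational eigenvalues. One of them is $(n-d)/2$, since $\nabla_e^gE=e$.
\end{proof}

\begin{corollary}\label{cor:unfolding}
Let $f$ be M-tame. The Brieskorn lattices of two universal unfoldings of $f$ are isomorphic by a map which is the identity at $x^o$. The Frobenius structure attached to given initial data $(B,\omega)_{|x^o}$ is thus independent of the unfolding.
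\end{corollary}

\begin{proof}
Identify the two universal families of germs by a map which is the identity on the special fibre. The two markings of (V3) then agree at $x^o$. The resulting formal isomorphism is the identity at $x^o$, so it converges by Lemma~\ref{lem:conv}. Last, a solution to Birkhoff's problem at $x^o$ has a unique extension to $X$ \cite[Chap.~VI]{Sabbah}.
\end{proof}

\subsection{The converse theorem}

\begin{theorem}\label{th:main}
Let $X$ be a germ of Frobenius manifold of corank $m$, and let $n\geq m+3$ be even. The following properties are equivalent:
\begin{enumerate}
\item the spectral cover of $X$ is smooth and its Stokes matrices are integral;
\item $X$ is defined by a primitive form of $G_0(F,D)$, where $F$ is a deformation, universal above a domain $D$, of a convenient nondegenerate Laurent polynomial in $n$ variables;
\item the same holds with some M-tame function on some affine manifold.
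\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (2) implies (3). Under (3), the spectral cover is the critical set of a universal family, hence is smooth. The Stokes matrices are integral by (V1), (V3) and Proposition~\ref{prop:integral}.

Assume (1). Theorem~\ref{th:smooth} provides a universal family $(F_p)$ in $n$ variables, deforming germs $f_p$ of corank at most $m$, and a marking of $G_0(X)$. By Proposition~\ref{prop:integral}, its Stokes form $L$ is integral. By Theorem~\ref{th:laurent} below, $(f_p)$ and $L$ are realized by a convenient nondegenerate Laurent polynomial $f$ above a domain $D$. Choose Laurent polynomials $\varphi_j$ inducing a basis of the product of the Jacobian algebras of $f$ above $D$, and put $F=f+\sum x_j\varphi_j$. The germs of $F$ form a universal family, which we identify with $(F_p)$. The marked structures $G_0(F,D)$ and $G_0(X)$ then have the same Stokes form. They are isomorphic by Theorem~\ref{th:stokes}, and we conclude by \S\ref{subsec:primitive}.
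\end{proof}

\begin{remarks}\label{rem:final}\mbox{}
\begin{enumerate}
\item There are semisimple Frobenius manifolds of dimension two with Stokes matrix $\left(\begin{smallmatrix}1&3\\0&1\end{smallmatrix}\right)$ \cite{Dubrovin96}. The monodromy of $G_0(X)$ has trace $\pm7$, so it is not quasi-unipotent. Hence $D$ cannot contain all the critical values in this case.
\item At a semisimple point, $C$ is smooth and one can take $n=4$. The Stokes matrices of the quantum cohomology of projective spaces and of Grassmannians are integral \cite{Guzzetti,Ueda}. The germ of big quantum cohomology of such a variety, at \emph{every} point of its analytic continuation where the spectral cover is smooth, is therefore given by a Laurent polynomial above a domain.
\end{enumerate}
\end{remarks}

\section{Laurent polynomials with prescribed Stokes data}\label{sec:laurent}

We keep the notation of \S\ref{subsec:vanishing}.

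\begin{theorem}\label{th:laurent}
Let $n\geq4$ be even, let $(f_p)$ be a finite family of germs in $n$ variables with isolated critical points of corank at most $n-3$, and let $L$ be an admissible form which is integral on $H_\ZZ$. There exist a convenient nondegenerate Laurent polynomial $f$ in $n$ variables, a domain $D$, and an identification of the germs of $f$ at its critical points above $D$ with the $f_p$, for which the Stokes form is $L$.
\end{theorem}

By (V3), we have to prescribe the intersection numbers of vanishing cycles. Let $I_{ij}$ ($i<j$) be integral bilinear forms on $H_{i,\ZZ}\times H_{j,\ZZ}$. Consider a holomorphic function on a complex manifold, some critical points of which are identified with the $f_p$. We say that it \emph{realizes} $(I_{ij})$ if the elements of a basis of each $H_{i,\ZZ}$ extend to continuous families of compact cycles in the smooth part of the fibres above $\ell_i\smallsetminus\{c_i\}$, with intersection numbers $I_{ij}$ above $t_0$.

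This property is \emph{stable}: it persists under a small deformation of the function which preserves its jets of high order at the marked points, and under a small deformation of the paths. Indeed, such a deformation of the function is trivial near the marked points, by finite determinacy \cite{AGV}. Away from these points, the cycles sweep out a compact set along which the function is a submersion.

Put $k=n-2$, and write $f_p=g_p(z_1,\dots,z_{k-1})+z_k^2+vw$. We first realize arbitrary forms $I_{ij}$ for the germs $g_p+z_k^2$, whose Milnor lattices are identified with those of the $f_p$ by double suspension.

\subsection{A family of hypersurfaces along a tree}\label{subsec:tree}
Let $N$ be a large even integer. Denote by $\cP$ the space of polynomials of degree $N$ in $k$ variables which define a smooth projective hypersurface, transversal to the hyperplane at infinity. As $k-1$ is odd, the middle homology of such a hypersurface is a unimodular symplectic lattice $\Lambda$, whose rank tends to infinity with $N$. By Beauville's theorem \cite[Th.~4]{Beauville}, the monodromy group of smooth hypersurfaces of odd dimension and even degree is the full symplectic group. As $\cP$ is Zariski open in the space of their equations,
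\begin{equation}\label{eq:beauville}
\pi_1(\cP)\longrightarrow\Sp(\Lambda)\quad\text{is onto.}
\end{equation}

\begin{lemma}\label{lem:Q}
There exists a polynomial $Q$ of degree $N$ in $k$ variables, with smooth leading form, whose germs at its critical points of value $c_1,\dots,c_r$ are the $g_p+z_k^2$, and such that the transport of vanishing cycles to a regular fibre $Q=t_1$ along suitable paths embeds $H_\ZZ$ as a direct summand of $\Lambda$.
\end{lemma}

\begin{proof}
Let $g$ be a general polynomial of degree $N$ in $k-1$ variables having, at fixed distinct points, the same jets of high order as the $g_p$. Its leading form has an isolated singularity and, by Bertini's theorem, it has no other critical point of value $c_i$. Choose a disc containing its critical values, and take $t_1$ on the boundary. Let $h(z_k)$ be a Morse polynomial of degree $N$ with distinct critical values, one of them being $0$ and the others very large. Put $Q=g+h$.

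By the Thom-Sebastiani formula (see \cite{AGV,NS}), the middle homology of the affine fibre of $Q$ is the tensor product $H_g\otimes H_h$ of the lattices of vanishing cycles, and its Seifert form is the tensor product of theirs, up to sign. A distinguished system of paths in our disc identifies $H_\ZZ$ with a direct summand of $H_g\otimes\epsilon$, where $\epsilon\in H_h$ vanishes at the value $0$. The Dynkin diagram of $h$ is connected, with simple edges; let $\epsilon'$ be a neighbour of $\epsilon$ in it. The intersection pairing between $H_g\otimes\epsilon$ and $H_g\otimes\epsilon'$ is the Seifert form of $g$, up to sign and transposition, so it is unimodular. Every linear form on $H_\ZZ$ is therefore the intersection with some element of $\Lambda$, which gives the assertion.
\end{proof}

\begin{proposition}\label{prop:tree}
For any $(I_{ij})$, there exists a polynomial $R(t,z)$ such that, above a neighbourhood of $\bigcup\ell_i$, the differential $dR$ does not vanish on $Z=\{R=0\}$, and the function $t:Z\to\CC$ realizes $(I_{ij})$ for the germs $g_p+z_k^2$.
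\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:Q} and \ref{lem:symplectic}, there exist $\gamma_1,\dots,\gamma_r\in\Sp(\Lambda)$ with $\langle\gamma_ia,\gamma_jb\rangle=I_{ij}(a,b)$ for $i<j$. Let $K\subset\CC$ be the union of the paths $\ell_i$ and of small closed discs centered at the $c_i$. Define a continuous family of polynomials $(Q_t)_{t\in K}$ as follows. On the discs, $Q_t=Q-t$. As $t$ runs along the remaining part of $\ell_i$, $Q_t$ first goes to $Q-t_1$ along the $i$-th path of Lemma~\ref{lem:Q}, and then describes a loop in $\cP$ with monodromy $\gamma_i$, which exists by \eqref{eq:beauville}. The affine hypersurfaces $Q_t=0$ form a fibre bundle over $K\smallsetminus\{c_1,\dots,c_r\}$, and the vanishing cycles have intersection numbers $I_{ij}$ above $t_0$.

The complement of $K$ is connected, and $Q_t$ is holomorphic in the interior of $K$. By Mergelyan's theorem, $Q_t$ is a uniform limit of polynomial families $R(t,\cdot)$. After a small correction, we may assume that $R(t,\cdot)-Q_t$ vanishes to a given high order at each $c_i$.

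Consider the linear homotopy between the two families. If the approximation is good enough, it stays in $\cP$ for $t\neq c_i$. This is clear outside the discs. On a disc, the leading form remains smooth, and the discriminant keeps its order of vanishing at $c_i$, so it has no other zero by Rouch\'e's theorem. Near a singular point of the fibre at $c_i$, the total space is throughout the homotopy the graph of a function $t(z)$ with the same jet of high order as $Q$. By finite determinacy, these germs form a trivial family. The intersection numbers are thus constant during the homotopy, and $R$ has the required properties.
\end{proof}

\subsection{Proof of Theorem~\ref{th:laurent}}
We pass from $Z$ to a torus in three steps.

(1) The function $t+vw$ on $Z\times\CC^2$ has the germs $f_p$. If $(a_t)$ is a family of vanishing cycles in $Z$ above $\ell_i$, its double suspension in the fibre at $t'\in\ell_i$ is
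\[
\bigcup_{t\in\ell_i\text{ from }c_i\text{ to }t'}a_t\times\{(v,w)\mid vw=t'-t,\ |v|=|w|\}.
\]
For $t'=t_0$, two such cycles attached to distinct paths meet only above $t=t_0$. There, each is the product of a cycle of $Z$ with a disc in $\CC^2$, and the two discs meet transversally at the origin. So $t+vw$ realizes $(\pm I_{ij})$, with signs which depend only on $n$ and on the paths. We choose $(I_{ij})$ so that these are the intersection numbers which correspond to $L$ in (V3).

(2) Consider the polynomial in $n$ variables
\[
P(t,z,s)=t+sR(t,z).
\]
Let $Z'$ be a relatively compact open part of the smooth locus of $Z$ containing the cycles. As the part of $Z$ considered in Proposition~\ref{prop:tree} is Stein, there is near $\ov{Z'}$ a holomorphic vector field $\eta$ with $\eta(R)=1$. Its flow identifies a neighbourhood of $Z'$ in $\CC^{k+1}$ with a product $\{(\zeta,v)\mid\zeta\in Z',\ |v|<\delta\}$, on which $R=v$. Write $t=t(\zeta)+v\,\alpha(\zeta,v)$ and put $w=s+\alpha$. Then
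\[
P=t(\zeta)+vw\qquad\text{on }Z'\times\{|v|<\delta\}\times\CC.
\]
The map $(v,w)\mapsto(\lambda v,w/\lambda)$, with $\lambda>0$ small, sends the cycles of step (1) into this open set. Hence $P$ realizes the required intersection numbers. After a translation of $\CC^n$, we may assume that the marked points and the cycles lie in $(\CC^*)^n$.

(3) Let $\Gamma$ be a large cube centered at the origin, containing the support of $P$ in its interior. Put $f=P+P'$, where $P'$ is a small general Laurent polynomial supported in $\Gamma$ and vanishing to a high order at the marked points. If $\Gamma$ is large enough, its interior monomials already generate the jets of this order at these points. The coefficients of $f$ on $\partial\Gamma$ are thus general, so $f$ is convenient and nondegenerate \cite{Kouchnirenko}. Moreover, the polynomials $P'$ have no common zero in the torus besides the marked points. By Bertini's theorem, these are the only critical points of $f$ with value $c_1,\dots,c_r$.

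By stability, $f$ has the germs $f_p$ at the marked points and realizes the same intersection numbers as $P$. This remains true after we slightly move the paths $\ell_i$ off the other critical values of $f$, which are finite in number. Let $D$ be a Jordan neighbourhood of $\bigcup\ell_i$ whose closure contains none of these other values. Since $f$ is M-tame, it is a fibre bundle above $D\smallsetminus\{c_1,\dots,c_r\}$, and our continuous families of cycles represent the parallel transport in this bundle. By (V3), the Stokes form is $L$.\qed

\appendix
\section{A lemma on symplectic lattices}

\begin{lemma}\label{lem:symplectic}
Let $\Lambda$ be a unimodular symplectic lattice of rank at least $6\mu$, and let $\bigoplus_{i=1}^rH_{i,\ZZ}$ be a direct summand of rank $\mu$. For any integral bilinear forms $I_{ij}$ on $H_{i,\ZZ}\times H_{j,\ZZ}$ $(i<j)$, there exist $\gamma_1,\dots,\gamma_r\in\Sp(\Lambda)$ such that $\langle\gamma_ia,\gamma_jb\rangle=I_{ij}(a,b)$ for $a\in H_{i,\ZZ}$ and $b\in H_{j,\ZZ}$.
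\end{lemma}

\begin{proof}
Let $(a_\alpha)$ be a basis of the summand, adapted to its decomposition. By unimodularity, there exist $b_\beta\in\Lambda$ with $\langle a_\alpha,b_\beta\rangle=\delta_{\alpha\beta}$.

We may assume that $\langle b_\alpha,b_\beta\rangle=0$. Indeed, any vector lies in a hyperbolic plane, so by induction the $2\mu$ vectors $a_\alpha,b_\beta$ lie in a unimodular sublattice of rank at most $4\mu$. Its orthogonal complement contains a symplectic family $(e_\alpha,e'_\alpha)_{\alpha\leq\mu}$, with $\langle e_\alpha,e'_\alpha\rangle=1$. It is then enough to replace $b_\beta$ by $b_\beta+e_\beta-\sum_{\alpha<\beta}\langle b_\alpha,b_\beta\rangle e'_\alpha$.

For a symmetric integral matrix $M$, the map
\[
\gamma_M(a)=a+\sum_{\alpha,\beta}M_{\alpha\beta}\langle a,b_\alpha\rangle b_\beta
\]
now belongs to $\Sp(\Lambda)$, and
\[
\langle\gamma_Ma_\alpha,\gamma_{M'}a_\beta\rangle=\langle a_\alpha,a_\beta\rangle+M'_{\alpha\beta}-M_{\alpha\beta}.
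\]
Define $M^j_{\alpha\beta}=M^j_{\beta\alpha}=I_{ij}(a_\alpha,a_\beta)-\langle a_\alpha,a_\beta\rangle$ when $a_\beta\in H_{j,\ZZ}$ and $a_\alpha\in H_{i,\ZZ}$ for some $i<j$, and let the other entries of $M^j$ be zero. For such $\alpha,\beta$ we have $M^i_{\alpha\beta}=0$, so the elements $\gamma_j=\gamma_{M^j}$ have the required property.
\end{proof}

\end{document}
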